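\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\les}{\lesssim}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Spectral multipliers and polynomial growth]{Spectral multipliers of discrete Laplacians, Wiener's lemma and groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group. Each finitely supported symmetric probability measure $\mu$ on $G$ defines a discrete Laplacian
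\[
\Delta_\mu f=f-\mu*f .
\]
We prove that all these operators satisfy a multiplier theorem of Mikhlin--H\"ormander type if and only if $G$ has polynomial growth. We also determine the discrete groups for which Wiener's lemma holds on $\ell^p$, for any given $p\ne2$: they are the groups with no ICC quotient. In particular, a finitely generated group has a symmetric group algebra $\ell^1(G)$ if and only if it is virtually nilpotent. On amenable groups without Shalom's property $\HFD$, such as the Grigorchuk group, we show that scale invariant multipliers on $\ell^p$ are holomorphic in the sector of half-angle $\arcsin|1-2/p|$, which is sharp. On the lamplighter group, the multiplier theorem holds for one Laplacian and fails for another.
\end{abstract}\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $G$ be a discrete group with counting measure. By a \emph{discrete Laplacian} on $G$ we mean an operator
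\[
\Delta f(x)=\Delta_\mu f(x)=\sum_{g\in G}\mu(g)\big(f(x)-f(g^{-1}x)\big),
\]
where $\mu$ is a finitely supported probability measure with $\mu(g^{-1})=\mu(g)$. We call $\Delta$ \emph{generating} if the support of $\mu$ generates $G$. The operator $\Delta$ is self-adjoint on $\ell^2(G)$ with spectrum in $[0,2]$. For $1<p<\infty$, we say that $\Delta$ satisfies $(H_p)$ if there are an integer $s$, called the order, and a constant $C$ such that
\begin{equation}\tag{$H_p$}
\|F(\Delta)\|_{p\to p}\le C\|F\|_{(s)},\qquad
\|F\|_{(s)}:=|F(0)|+\max_{0\le k\le s}\ \sup_{\lambda>0}|\lambda^kF^{(k)}(\lambda)|,
\end{equation}
for all $F:[0,\infty)\to\CC$ of class $C^s$ on $(0,\infty)$. This is the Mikhlin--H\"ormander theorem with an unspecified number of derivatives.

On $\ZZ$, Bui and Duong \cite{BD} proved such a theorem on the whole scale of Hardy, Besov and Triebel--Lizorkin spaces, after the work \cite{ABR} on multipliers of Laplace transform type. For $\ZZ^d$ see \cite{COSY,BBC}. Alexopoulos \cite{Al} proved $(H_p)$ for all $1<p<\infty$ on every finitely generated group of polynomial growth. By Gromov's theorem \cite{Gr}, these are the finitely generated virtually nilpotent groups.

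In other settings, growth does not decide the matter. Multipliers must be holomorphic on noncompact symmetric spaces \cite{CS} and for some sub-Laplacians on solvable Lie groups \cite{CM}. Yet finitely many derivatives suffice for certain Laplacians on other solvable Lie groups of exponential growth \cite{He} and on flow trees \cite{MSTV}. For discrete groups this leaves the following questions:
\begin{itemize}
\item on which groups does the multiplier theorem hold, and does this depend on the Laplacian?
\item on which groups is the spectrum of a convolution operator the same on $\ell^p$ and on $\ell^2$?
\end{itemize}
Our answers fall into four parts.

\medskip
\noindent(1) \textit{The multiplier theorem characterizes polynomial growth.} The main result is a converse to the theorem of Alexopoulos.

\begin{theorem}\label{thm-main}
For a finitely generated group $G$, the following are equivalent:
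\begin{enumerate}[\rm(a)]
\item $G$ has polynomial growth;
\item every discrete Laplacian on $G$ satisfies $(H_p)$ for all $1<p<\infty$;
\item $G$ is amenable, and there is $p\in(1,\infty)\setminus\{2\}$ such that every discrete Laplacian on $G$ satisfies $(H_p)$.
\end{enumerate}
\end{theorem}

No uniformity is assumed: the order and the constant may depend on the Laplacian and on $p$.

\medskip
\noindent(2) \textit{Wiener's lemma.} A group is \emph{ICC} if it is nontrivial and all its conjugacy classes other than $\{e\}$ are infinite. A finitely generated group has no ICC quotient if and only if it is virtually nilpotent \cite{DM,Mc}.

\begin{theorem}\label{thm-Wiener}
Let $G$ be any discrete group and let $p\in[1,\infty]\setminus\{2\}$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $G$ has no ICC quotient;
\item if $f\in\ell^1(G)$ and convolution by $f$ is invertible on $\ell^2(G)$, then it is invertible on $\ell^p(G)$;
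\item convolution by every self-adjoint $f\in\ell^1(G)$ has real spectrum on $\ell^p(G)$.
\end{enumerate}
\end{theorem}

For $p=1$, condition (c) says that the algebra $\ell^1(G)$ is \emph{symmetric}, or that $G$ is \emph{Hermitian}. Describing these groups is a classical problem. Finitely generated groups of polynomial growth are Hermitian \cite{LP,Lo}. Groups containing a free semigroup on two generators are not \cite{Je}, and neither are some locally finite groups \cite{FRW}. Samei and Wiersma \cite{SW} proved that Hermitian groups are amenable. To our knowledge no characterization was known, even for finitely generated groups. Theorem \ref{thm-Wiener} shows, for instance, that no group of intermediate growth is Hermitian, although on such groups all finitely supported self-adjoint functions have real spectrum \cite{Hu}.

Condition (a) is the one by which Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} characterized the Choquet--Deny groups, and we borrow their switching elements.

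\medskip
\noindent(3) \textit{Holomorphic extension of multipliers.} A finitely generated group has \emph{property $\HFD$} if every unitary representation with nonzero first reduced cohomology has a nonzero finite dimensional subrepresentation. Shalom \cite{Sh} proved that an infinite amenable group with this property has a finite index subgroup with infinite abelianization. So the property fails for all infinite finitely generated amenable torsion groups, the Grigorchuk group among them. It also fails for $\ZZ\wr\ZZ$ \cite{Sh}.

\begin{theorem}\label{thm-holo}
Let $\Delta$ be a generating Laplacian on a finitely generated amenable group without property $\HFD$. Let $p\in(1,\infty)\setminus\{2\}$ and $\theta_p=\arcsin|1-2/p|$. Suppose that $F$ is bounded on $[0,\infty)$, continuous on $(0,\infty)$, and
\[
M:=\sup_{t\ge1}\|F(t\Delta)\|_{p\to p}<\infty .
\]
Then $F$ extends to a holomorphic function on $\{|\arg w|<\theta_p\}$, bounded by $M$.
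\end{theorem}

The angle is sharp. Indeed, Carbonaro and Dragi\v cevi\'c \cite{CD} showed that the generator of any symmetric Markov semigroup has a bounded holomorphic functional calculus in every larger sector. These Laplacians therefore behave like the Ornstein--Uhlenbeck operator, for which the analogue of Theorem \ref{thm-holo} is due to Hebisch, Mauceri and Meda \cite{HMM}. In particular, the spectral cutoffs used in \cite{BD} to define Besov and Triebel--Lizorkin spaces are not uniformly bounded on $\ell^p$ on these groups.

\medskip
\noindent(4) \textit{Dependence on the Laplacian.} Our last two results show that a single Laplacian does not suffice in Theorem \ref{thm-main}.

\begin{theorem}\label{thm-linear}
Let $G$ be a finitely generated group which is linear or virtually solvable, but not virtually nilpotent. For each $p\in[1,\infty]\setminus\{2\}$, some generating Laplacian has non-real spectrum on $\ell^p(G)$.
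\end{theorem}

\begin{theorem}\label{thm-lamp}
Let $G=(\ZZ/2\ZZ)\wr\ZZ$, with lamp generator $a$ and shift $b$, and let $\mu$ be uniform on $\{b,ab,b^{-1},b^{-1}a\}$. Then $\Delta_\mu$ satisfies $(H_p)$ with order $4$ for all $1<p<\infty$.
\end{theorem}

The Laplacians in Theorem \ref{thm-main} are not required to be generating. Our proofs show that generating ones suffice in (b) if $G$ is non-amenable, linear or virtually solvable, or does not have property $\HFD$. We do not know whether they always suffice.

\medskip
Section 2 contains two lemmas on spectra. Theorems \ref{thm-Wiener}, \ref{thm-linear} and \ref{thm-holo} are proved in Sections 3, 4 and 5. In Section 6 we prove Theorem \ref{thm-main} by an induction modelled on the proofs of Gromov's theorem in \cite{Gr,Oz}. There the order of the multiplier theorem takes the place of the degree of growth. Section 7 treats the lamplighter group.

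\section{Spectra of convolution operators}

We fix the following notation.
\begin{itemize}
\item Convolution is written as a product, and $g\in G$ is identified with the point mass $\delta_g$. Multiplication by an indicator, a weight or a character is pointwise. The adjoint of $f$ is $f^*(x)=\overline{f(x^{-1})}$.
\item For $f\in\ell^1(G)$, the norm, spectrum and spectral radius of $\xi\mapsto f\xi$ on $\ell^p(G)$ are $\|f\|_{p\to p}$, $\sigma_p(f)$ and $r_p(f)$.
\item A convolution operator $R$ is identified with its kernel. Thus $\|R\|_p$ means $\|R\delta_e\|_p$, and $\|R\|_p\le\|R\|_{p\to p}$.
\item $\beta_p(f)=\max\{|\im\zeta|:\zeta\in\sigma_p(f)\}=\max_\pm\log r_p(e^{\pm if})$.
\item $A\les B$ stands for $A\le CB$, with $C$ independent of the variables in $A$ and $B$.
\end{itemize}

If $f$ is supported in a subgroup $\Gamma$, its norms and spectra on $\ell^p(G)$ and $\ell^p(\Gamma)$ agree, because the first space is an $\ell^p$-sum of copies of the second. The same holds for the norms of $F(\Delta)$. By duality, $\beta_p(f)=\beta_{p'}(f)$ when $f=f^*$, and $F(\Delta)$ has the same norm on $\ell^p$ and $\ell^{p'}$. So we may take $p<2$ in all negative results.

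If $\zeta\notin\sigma_2(\Delta)$, then $(\zeta-\lambda)^{-1}$ agrees on $\sigma_2(\Delta)$ with a function in $C_c^\infty(\RR)$. Hence
\begin{equation}\label{eq-real}
(H_p)\quad\Longrightarrow\quad\sigma_p(\Delta)\subset\sigma_2(\Delta)\subset\RR .
\end{equation}

The first lemma is a standard transference principle.

\begin{lemma}\label{lem-quotient}
Let $N$ be an amenable normal subgroup of $G$, let $f\in\ell^1(G)$, and let $\bar f$ be its push-forward to $G/N$. Then $\|\bar f\|_{p\to p}\le\|f\|_{p\to p}$ for $1\le p<\infty$. Consequently $\beta_p(\bar f)\le\beta_p(f)$.
\end{lemma}

\begin{proof}
Choose a section $\sigma:G/N\to G$ and write $g\sigma(q)=\sigma(\bar gq)c(g,q)$ with $c(g,q)\in N$. For finitely supported $\xi$ on $G/N$ and finite $A\subset N$, put $\xi_A(\sigma(q)n)=\xi(q)1_A(n)$. Then $\|\xi_A\|_p\|\eta_A\|_{p'}=|A|\|\xi\|_p\|\eta\|_{p'}$ and
\[
\frac{\langle f\xi_A,\eta_A\rangle}{|A|}=\sum_{g,q}f(g)\xi(q)\overline{\eta(\bar gq)}\,\frac{|A\cap c(g,q)A|}{|A|}.
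\]
Along F\o lner sets of $N$ this tends to $\langle\bar f\xi,\eta\rangle$. For the last assertion, apply the inequality to the powers of $e^{\pm if}$.
\end{proof}

\begin{lemma}\label{lem-sub}
Let $f,h\in\ell^1(G)$.
\begin{enumerate}[\rm(a)]
\item If $\beta_p(f+xh)=0$ for all $x\in\RR$, then $\beta_p(f+zh)\le\|h\|_1|\im z|$ for all $z\in\CC$.
\item If $\beta_p(f+xh)=0$ for all $x>0$, then $\beta_p(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Vesentini's theorem, the logarithm of the spectral radius of a holomorphic family of operators is subharmonic. Hence $u(z)=\beta_p(f+zh)$ is subharmonic on $\CC$, and $u(z)\le\|f\|_1+|z|\|h\|_1$. Part (a) is the Phragm\'en--Lindel\"of principle in the upper and lower half-planes. Part (b) holds because a segment is not thin at its endpoint, so that $u(0)=\limsup_{x\downarrow0}u(x)$. All three facts can be found in \cite{Ra}.
\end{proof}

\section{Wiener's lemma}

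\subsection{ICC groups}
In this subsection $G$ is ICC, $1\le p<2$, and $\mathcal B$ is the closure of $\ell^1(G)$ in the bounded operators on $\ell^p(G)$. The elements $g$ in the next proof are the switching elements of \cite{FHTV}.

\begin{lemma}\label{lem-switch}
For every $R\in\mathcal B$ we have $\sup_{g\in G}\|RgR\|_p\ge\|R\|_p^2$.
\end{lemma}

\begin{proof}
Both sides are continuous on $\mathcal B$, so we may assume that $R$ has finite support $S$. Suppose that $agb=a'gb'$ for distinct pairs $(a,b),(a',b')\in S\times S$. Then $x=a'^{-1}a\ne e$ and $g^{-1}xg=b'b^{-1}$. This confines $g$ to one coset of the centralizer of $x$, which has infinite index. By B.~H. Neumann's lemma \cite{Ne}, finitely many cosets of subgroups of infinite index do not cover a group. So for some $g$ the products $agb$ are all distinct, and then $\|RgR\|_p=\|R\|_p^2$.
\end{proof}

\begin{lemma}\label{lem-seed}
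There is a finitely supported $f_0=f_0^*$ whose resolvent on $\ell^2(G)$ satisfies $\|(f_0-i)^{-1}\delta_e\|_p>16$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the supremum of $\|U\|_p$ over the unitary elements of $\ell^1(G)$. For $x\ne e$ and small $\epsilon>0$, the unitary $e^{i\epsilon(x+x^{-1})}$ has $\ell^2$ norm $1$ and at least two nonzero coefficients. Hence $\Lambda>1$. Lemma \ref{lem-switch} gives $\Lambda\ge\Lambda^2$, so $\Lambda=\infty$. Taking $(U+U^*)/4$ or $(U-U^*)/4i$, we find $u=u^*\in\ell^1(G)$ with $\|u\|_{2\to2}\le1/2$ and $\|u\|_p>16$.

In the reduced $C^*$-algebra of $G$, put $h=2u(1+\sqrt{1-4u^2})^{-1}$, so that $h(1+h^2)^{-1}=u$. The operator $R=(h-i)^{-1}$ satisfies $R+R^*=2u$. The kernels of $R$ and $R^*$ have the same $\ell^p$ norm, possibly infinite, so $\|R\delta_e\|_p>16$. Now approximate $h$ in operator norm by finitely supported self-adjoint functions. The kernels of their resolvents converge pointwise to that of $R$, and Fatou's lemma gives the result.
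\end{proof}

\begin{proposition}\label{prop-ICC}
There is a self-adjoint $f\in\ell^1(G)$ with $\beta_p(f)>0$.
\end{proposition}

\begin{proof}
Assume the contrary. Let $\Omega$ be the closed ball of radius $1/2$ about $f_0$ in $\ell^1(G)$. Each $f\in\Omega$ equals $h_1+ih_2$ with $h_1,h_2$ self-adjoint and $\|h_2\|_1\le1/2$. By Lemma \ref{lem-sub}(a), $\beta_p(f)\le1/2$. Thus $i$ lies in the unbounded component of the resolvent set, and $R(f)=(f-i)^{-1}$ belongs to $\mathcal B$. The function $N(f)=\|R(f)\|_p$ is finite and continuous on $\Omega$. Since $\ell^p\subset\ell^2$, the resolvents of $f_0$ on these two spaces have the same kernel, so $N(f_0)\ge16$.

We construct $f_k\in\Omega$ with
\[
N(f_k)\ge2^{k+4},\qquad\|f_{k+1}-f_k\|_1=2^{-k-2}.
\]
Given $f_0,\dots,f_k$, use Lemma \ref{lem-switch} to choose $g$ with $\|R(f_k)gR(f_k)\|_p\ge N(f_k)^2/2$. For $|z|\le2^{-k-2}$ we have $f_k+zg\in\Omega$. The $\ell^p$-valued function $z\mapsto R(f_k+zg)\delta_e$ is holomorphic near this disc, with derivative $-R(f_k)gR(f_k)\delta_e$ at $0$. By Cauchy's inequality, some $z$ with $|z|=2^{-k-2}$ satisfies
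\[
N(f_k+zg)\ge2^{-k-3}N(f_k)^2\ge2^{k+5}.
\]
Set $f_{k+1}=f_k+zg$. The sequence $f_k$ converges in $\Omega$ while $N(f_k)\to\infty$. This contradicts the continuity of $N$.
\end{proof}

\subsection{Groups with no ICC quotient}
The central step of the next proof follows the treatment of central extensions by Leptin and Poguntke \cite{LP,Po}. We formulate it for spectral radii, which lets us iterate it transfinitely.

\begin{proposition}\label{prop-FC}
If $G$ has no ICC quotient, then $r_1(f)=r_2(f)$ for all $f\in\ell^1(G)$.
\end{proposition}

\begin{proof}
For a normal subgroup $N$, let $\mathcal A_N$ be the convolution algebra of summable functions from $G/N$ to the bounded operators on $\ell^2(G)$. The map $Jf=\sum_gf(g)\,\bar g\otimes g$ is a homomorphism from $\ell^1(G)$ to $\mathcal A_N$. Put
\[
\|f\|_N=\|Jf\|=\sum_{C\in G/N}\|1_Cf\|_{2\to2},\qquad r_N(f)=\inf_n\|f^n\|_N^{1/n}.
\]
These quantities decrease as $N$ increases, and $r_{\{e\}}=r_1$, $r_G=r_2$.

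If $N$ is the union of a chain $(N_j)$, then $\|f\|_N=\inf_j\|f\|_{N_j}$. This is clear for finitely supported $f$, and follows in general because all these norms are at most $\|\cdot\|_1$. Hence $r_N=\inf_jr_{N_j}$. Fix $f$. By Zorn's lemma there is a maximal normal subgroup $N$ with $r_N(f)=r_1(f)$. We must show that $N=G$.

Suppose that $H=G/N$ is nontrivial. It then has a finite conjugacy class other than $\{e\}$. This class generates a normal subgroup $M$ whose centralizer in $H$ has finite index. In particular, the centre of $M$ has finite index in $M$. Taking $M$ or its centre, we obtain a nontrivial normal subgroup $Z$ of $H$ which is either finite, or finitely generated abelian with finite $H$-conjugacy classes. Let $N'$ be its preimage in $G$. We show that $r_N(f)\le r_{N'}(f)$, which contradicts maximality.

\smallskip
\noindent\textbf{Case 1: $Z$ is finite.} Restriction to a coset of a subgroup does not increase $\|\cdot\|_{2\to2}$. So $\|\cdot\|_N\le|Z|\,\|\cdot\|_{N'}$, and the claim follows.

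\smallskip
\noindent\textbf{Case 2: $Z$ is abelian.} Choose $\zeta$ in the spectrum of $Jf$ with $|\zeta|=r_N(f)$. As $\zeta$ is a boundary point of the spectrum, $\zeta-Jf$ lies in a maximal left ideal $L$. The representation $\pi$ of $\mathcal A_N$ on $\mathcal A_N/L$ is contractive and algebraically irreducible, and $\zeta$ is an eigenvalue of $\pi(Jf)$. By Schur's lemma, central elements act as scalars.

Each $z\in Z$ is a root of $\prod_{z'}(X-z')$, where $z'$ runs over the conjugates of $z$. The coefficients of this polynomial are central in the group ring of $H$. Thus $\pi(z\otimes1)$ is annihilated by a monic complex polynomial. Its positive and negative powers are bounded, so its minimal polynomial has simple roots of modulus one. Since $Z$ is finitely generated and abelian, there are finitely many unitary characters $\chi_j$ of $Z$ and bounded projections $P_j$ with
\[
\pi(z\otimes1)=\sum_j\chi_j(z)P_j,\qquad z\in Z .
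\]
Regard $\chi_j$ as a character of $N'$. If $h\in\ell^1(G)$ is supported in $N'$, then
\[
\pi(Jh)=\sum_j\pi(e\otimes\chi_jh)P_j,\qquad\|\chi_jh\|_{2\to2}=\|h\|_{2\to2}.
\]
Translating and summing over the cosets of $N'$, we get $\|\pi(Jh)\|\le\big(\sum_j\|P_j\|\big)\|h\|_{N'}$ for all $h\in\ell^1(G)$. With $h=f^n$ and $n\to\infty$, this gives $|\zeta|\le r_{N'}(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Wiener}]
Assume (a), and let $f$ be invertible on $\ell^2$. For small $\epsilon>0$, Proposition \ref{prop-FC} gives $r_1(1-\epsilon f^*f)<1$ and $r_1(1-\epsilon ff^*)<1$. So $f$ is invertible in $\ell^1(G)$, and (b) follows. Clearly (b) implies (c).

Suppose that (a) fails, and let $1\le p<2$. Define normal subgroups $N_\alpha$ transfinitely. Start with $N_0=\{e\}$, let $N_{\alpha+1}/N_\alpha$ be the union of the finite conjugacy classes of $G/N_\alpha$, and take unions at limit ordinals. Let $N$ be the terminal subgroup. Each factor is locally virtually abelian, so $N$ is amenable. By induction, $N$ lies in the kernel of every homomorphism onto an ICC group. Hence $G/N$ is nontrivial, and therefore ICC. Lift the function given by Proposition \ref{prop-ICC} on $G/N$ to a self-adjoint element of $\ell^1(G)$. By Lemma \ref{lem-quotient}, its spectrum on $\ell^p(G)$ is not real.
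\end{proof}

\section{Discrete Laplacians with non-real spectrum}

The argument of Section 3.1 gives no control on supports or signs. To obtain a Laplacian we need more structure.

\begin{definition}
A \emph{dilation} in $G$ consists of a subgroup $K$, an element $t$ normalizing $K$, and a function $|\cdot|:K\to[0,\infty)$, not identically zero, such that for some $\rho\in(0,1)$
\[
|k^{-1}|=|k|,\qquad|kk'|\le|k|+|k'|,\qquad|t^{-1}kt|=\rho|k|\qquad(k,k'\in K).
\]
\end{definition}

\begin{proposition}\label{prop-dilation}
Let $G$ be a finitely generated group containing a dilation, and let $1\le p<2$. Then some generating Laplacian has non-real spectrum on $\ell^p(G)$.
\end{proposition}

\subsection{Groups containing a dilation}
We first find a large resolvent on the integers.

\begin{lemma}\label{lem-seedZ}
Let $1\le p<2$. There are $y\in\RR$ and a finitely supported symmetric function $V\ge0$ on $2\ZZ$ with $\|(y+i-V)^{-1}\|_p>12$.
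\end{lemma}

\begin{proof}
Let $W\ge0$ be the function on $\ZZ^d$ with Fourier transform $\sum_j\cos\vartheta_j$. Since $e^{iW}$ is a tensor power, $\|e^{iW}\|_p=a^d$, and $a>1$ as in Lemma \ref{lem-seed}. By the Poisson formula,
\[
e^{iW}=\frac e\pi\int_\RR e^{iy}\big(1+(y-W)^2\big)^{-1}dy .
\]
For $|y|\ge2d$ the integrand has $\ell^1$ norm at most $4y^{-2}$. By partial fractions, its $\ell^p$ norm is always at most $\|(y+i-W)^{-1}\|_p$. Therefore
\[
a^d\le4d\sup_y\|(y+i-W)^{-1}\|_p+4 ,
\]
and we can fix $d$ and $y$ for which this norm exceeds $12$.

Let $V$ be the push-forward of $W$ under $n\mapsto2\sum_jn_jL^j$, where $L$ is a positive integer. Then $(y+i-V)^{-1}$ is the push-forward of $(y+i-W)^{-1}\in\ell^1(\ZZ^d)$. The map is injective on any given finite set for large $L$, so the $\ell^p$ norms converge as $L\to\infty$.
\end{proof}

Now fix a dilation. Replacing $t$ by a power and rescaling, we may assume that $\rho<1/4$ and that $|c|=1$ for some $c\in K$. No nonzero power $t^n$ lies in $K$. Otherwise $|t^n|=\rho|t^n|$, so $|t^n|=0$ and conjugation by $t^n$ would preserve $|\cdot|$. Thus each element of $\Gamma=\langle K,t\rangle$ is uniquely of the form $g=t^nk$. Put $\phi(g)=n$ and $D(g)=|k|$. Then $\phi$ is a homomorphism, and
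\begin{equation}\label{eq-D}
D(gt^n)=\rho^nD(g),\qquad|D(gc^{\pm1})-1|\le D(g).
\end{equation}

\begin{lemma}\label{lem-cone}
Let $R=\sum_nR(n)t^n$ have exponentially decaying coefficients, and suppose that $m=\|R\|_p\ge4$. Put $\tau=t^Nc$ and $A=R(\tau+\tau^{-1})$. Then $r_p(A)\ge m/4$ for all large $N$.
\end{lemma}

\begin{proof}
We damp $\tau^{-1}$ by an exponential weight, and then remove the weight. Put $M=2\|R\|_1$ and $Z=640M^2$, and fix an integer $k\ge2$ with $(2M)^{1/k}\le2$. Let $z=Z^{1/N}$ and define $\kappa>0$ by $\rho^{-\kappa}=z$. The map $f\mapsto f_z=z^\phi f$ respects convolution on $\Gamma$. Set
\[
B=Z^{-1}A_z=R_z\tau+Z^{-2}R_z\tau^{-1},
\]
and let $R'$ be the restriction of $R_z$ to $|n|\le N/2$. Since $z\to1$ as $N\to\infty$, for large $N$ we have
\[
\kappa\le1,\qquad\sum_n|R(n)|z^{k|n|}\le M,\qquad\|R'\|_p\ge\frac{3m}4,\qquad\|R_z-R'\|_1\le\frac1Z .
\]

Let $E=\{1/2\le D\le2\}$ and $\omega=\max(1,D)^\kappa$. For a function $\xi$ on $\Gamma$ put
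\[
a(\xi)=\|1_E\xi\|_p,\qquad b(\xi)=\|1_{E^c}\,\omega\,\xi\|_p .
\]
By \eqref{eq-D} the sets $Et^n$ are pairwise disjoint, and $Et^n\tau\subset E$ for $|n|\le N/2$. Hence $(1_E\xi)R'\tau$ is supported in $E$ and has norm $a(\xi)\|R'\|_p$. Since $\|B-R'\tau\|_1\le2M/Z$ and $\|B\|_1\le2M$, we get
\begin{equation}\label{eq-a}
a(\xi B)\ge\Big(\frac{3m}4-\frac{2M}Z\Big)a(\xi)-2Mb(\xi).
\end{equation}

Next let $g\in\Gamma$ and $n\in\ZZ$. If $gt^n\tau\notin E$, then $\rho^{n+N}D(g)>1/2$ by \eqref{eq-D}. It follows that $\max(1,D(gt^n\tau))\le3\rho^{n+N}D(g)$, and so
\[
\omega(gt^n\tau)\le3Z^{-1}z^{-n}\omega(g).
\]
In all cases $D(gt^n\tau^{-1})\le\rho^{-N}(1+\rho^nD(g))$, and so
\[
\omega(gt^n\tau^{-1})\le2Zz^{|n|}\omega(g).
\]
Summing over $n$, and using $\omega\le2$ on $E$, we obtain
\begin{equation}\label{eq-b}
b(\xi B)\le\frac{5M}Z\|\omega\xi\|_p\le\frac{10M}Z\big(a(\xi)+b(\xi)\big).
\end{equation}

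Let $\gamma=m/(16M)$. If $b(\xi)\le\gamma a(\xi)$, then \eqref{eq-a}, \eqref{eq-b} and the choice of $Z$ give
\[
a(\xi B)\ge\frac m2a(\xi),\qquad b(\xi B)\le\frac{20M}Za(\xi)\le\gamma a(\xi B).
\]
Starting from the point mass at $c\in E$, we conclude that $\|B^j\|_p=\|cB^j\|_p\ge(m/2)^j$ for all $j$.

Finally, $\|A_{z^k}\|_1\le2MZ^k\le(2Z)^k$. By H\"older's inequality,
\[
(Zm/2)^j\le\|(A^j)_z\|_p\le\|A^j\|_p^{1-1/k}\|(A^j)_{z^k}\|_p^{1/k}\le\|A^j\|_p^{1-1/k}(2Z)^j .
\]
Thus $r_p(A)^{1-1/k}\ge m/4\ge1$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-dilation}]
Assume that all generating Laplacians have real spectrum on $\ell^p$. Apply Lemma \ref{lem-sub}(b) with $h$ a generating symmetric measure of finite support. It shows that every finitely supported symmetric function $f\ge0$ has real spectrum.

Identify $\ZZ$ with $\langle t\rangle$, take $V$ and $y$ from Lemma \ref{lem-seedZ}, and put $R=(y+i-V)^{-1}$. Its Fourier transform is analytic, so its coefficients decay exponentially. Lemma \ref{lem-cone}, with $N$ large and odd, gives $r_p(A)\ge3$.

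On the other hand, $V+x(\tau+\tau^{-1})$ has real spectrum for $x\ge0$. Conjugation by $(-1)^\phi$ on $\ell^p(\Gamma)$ fixes $V$ and changes the sign of $x$. So the spectrum is real for all $x\in\RR$. By Lemma \ref{lem-sub}(a), the operator
\[
1-xA=R\big(y+i-V-x(\tau+\tau^{-1})\big)
\]
is invertible for all complex $x$ with $|x|<1/2$. Hence $r_p(A)\le2$, a contradiction.
\end{proof}

\subsection{Groups containing no dilation}
The next lemma restates arguments of Milnor \cite{Mi} and Wolf \cite{Wo}. Recall that a group is virtually polycyclic if and only if it has a finite subnormal series whose factors are finite or infinite cyclic. The number of infinite factors is its Hirsch length.

\begin{lemma}\label{lem-MW}
Suppose that $G$ contains no dilation. Let $\Gamma$ be a finitely generated subgroup, and let $K$ be a normal subgroup of $\Gamma$ with $\Gamma/K$ virtually polycyclic. Then $K$ is finitely generated and $\Gamma/K$ is virtually nilpotent.
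\end{lemma}

\begin{proof}
For the first assertion we may assume, by induction along the series, that $\Gamma/K\cong\ZZ$. Let $t$ lift a generator. Then $K$ is generated by the conjugates $c_j=t^jct^{-j}$, $j\in\ZZ$, of finitely many elements $c$. Fix one $c$ and put $H_j=\langle c_i:i\le j\rangle$. If $c_0\notin H_{-1}$, then $|k|=\inf\{2^j:k\in H_j\}$ defines a dilation on $\bigcup_jH_j$ with $\rho=1/2$. Hence $c_0\in\langle c_{-L},\dots,c_{-1}\rangle$ for some $L$. By induction this subgroup contains every $c_j$ with $j\ge0$. The same argument with $t^{-1}$ handles $j\le0$.

Suppose next that $\Gamma/K$ is not virtually nilpotent. The first term of its series which is not virtually nilpotent has the form $P\rtimes\langle t\rangle$, with $P$ virtually nilpotent. Let $P_0$ be a characteristic torsion-free nilpotent subgroup of finite index in $P$. The element $t$ acts on the factors of the upper central series of $P_0$, which are free abelian of finite rank. If all eigenvalues had modulus one, they would be roots of unity by Kronecker's theorem. Some power $t^n$, $n\ge1$, would then act unipotently on each factor, and $P_0\langle t^n\rangle$ would be a nilpotent subgroup of finite index.

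So some term of the upper central series has a nonzero homomorphism $\chi$ to $(\CC,+)$ with $\chi(t^{-1}kt)=\xi\chi(k)$ and $|\xi|\ne1$. After replacing $t$ by $t^{-1}$ if necessary, the pull-back of $|\chi|$ to $\Gamma$ is a dilation. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-linear}]
By Proposition \ref{prop-dilation}, it is enough to find a dilation. Suppose there is none. Then $G$ contains no free group of rank two, since the commutator subgroup of that group is not finitely generated. By the Tits alternative, $G$ is virtually solvable in the linear case as well. Applying Lemma \ref{lem-MW} along the derived series of a solvable subgroup of finite index, we see that $G$ is virtually polycyclic. By the same lemma it is virtually nilpotent, contrary to the hypothesis.
\end{proof}

\section{Holomorphic extension of spectral multipliers}

Let $G$ and $\Delta=\Delta_\mu$ be as in Theorem \ref{thm-holo}. Reduced cohomology classes are represented by $\mu$-harmonic cocycles; see \cite{Oz}. Hence there are an orthogonal representation $\pi$ on a real Hilbert space, with no nonzero finite dimensional subrepresentation, and a map $b$ from $G$ to that space such that
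\[
b(xy)=b(x)+\pi(x)b(y),\qquad\sum_g\mu(g)b(g)=0,\qquad\sum_g\mu(g)\|b(g)\|^2=1 .
\]
Put $\psi(g)=\|b(g)\|^2$, and let $h_t$ be the kernel of $e^{-t\Delta}$. The following law of large numbers is due to Erschler and Ozawa \cite{EO}. We include its short proof.

\begin{lemma}\label{lem-LLN}
For $w,\tau>0$ we have $\sum_gh_{\tau t}(g)e^{-w\psi(g)/t}\to e^{-\tau w}$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $X_n=s_1\cdots s_n$ be the random walk with step law $\mu$. Put
\[
T=\sum_g\mu(g)\,\pi(g)\otimes\pi(g),\qquad\zeta=\sum_g\mu(g)\,b(g)\otimes b(g).
\]
A fixed vector of $T$ is invariant under $\pi\otimes\pi$. It is thus a Hilbert--Schmidt operator commuting with $\pi$, and must be zero. Since $b(X_n)$ is a martingale, the mean ergodic theorem gives, for each vector $v$,
\[
\EE\langle b(X_n),v\rangle^2=\sum_{j<n}\langle T^j\zeta,v\otimes v\rangle=o(n).
\]
Moreover, $\psi(X_n)-n$ is a martingale with increments
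\[
\psi(s_{n+1})-1-2\langle b(X_n^{-1}),b(s_{n+1})\rangle .
\]
These have variance $o(n)$, because $X_n^{-1}$ has the same law as $X_n$. Hence $\psi(X_n)/n\to1$ in probability. Finally, $h_t$ is the law of $X_n$ when $n$ is an independent Poisson variable of mean $t$.
\end{proof}

The test functions in the next proof are powers of the Radon--Nikodym derivatives of the Gaussian action associated with $b$; such actions are studied in \cite{AIM}.

\begin{proof}[Proof of Theorem \ref{thm-holo}]
By amenability, for each $t\ge1$ there is a finite set $A=A_t\subset G$ with
\begin{equation}\label{eq-Folner}
\sum_g\big(h_t(g)+h_{2t}(g)\big)\Big(1-\frac{|A\cap gA|}{|A|}\Big)\le\frac1t .
\end{equation}
Let $K_t$ be the kernel of $F(t\Delta)$, and define the entire function
\[
\Phi_t(w)=\frac1{|A|}\sum_{x,y\in A}K_t(xy^{-1})\,e^{-w\psi(xy^{-1})/t}.
\]

Let $(Y_x)$ be a centred Gaussian process with covariance $\langle b(x^{-1}),b(y^{-1})\rangle$. Then $\EE Y_x^2=\psi(x)$ and $\EE(Y_x-Y_y)^2=\psi(xy^{-1})$. For $a>0$ put
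\[
u(x)=\exp\big(\sqrt{2a/t}\;Y_x-a\psi(x)/t\big).
\]
A Gaussian integration gives $\EE u(x)=1$ and, for $z\in\CC$,
\[
\EE\big[u(y)^zu(x)^{1-z}\big]=\exp\big(-az(1-z)\psi(xy^{-1})/t\big).
\]
Consequently
\begin{equation}\label{eq-Phi}
\Phi_t\big(az(1-z)\big)=\frac1{|A|}\,\EE\sum_{x\in A}u(x)^{1-z}\big[F(t\Delta)(1_Au^z)\big](x).
\end{equation}

First take $z=1/p+iv$ with $v\in\RR$. By H\"older's inequality, the right side of \eqref{eq-Phi} has modulus at most $M|A|^{-1}\EE\sum_Au=M$. We have
\[
z(1-z)=\frac1{pp'}+v^2+iv\Big(1-\frac2p\Big),\qquad\Big(1-\frac2p\Big)^2+\frac4{pp'}=1 .
\]
So the argument of $z(1-z)$ takes every value in $[-\theta_p,\theta_p]$, the extremes occurring at $v^2=1/(pp')$. Since $a>0$ is arbitrary, $|\Phi_t|\le M$ on the sector $|\arg w|<\theta_p$.

Next fix $w>0$ and take $z=1/2$, $a=4w$. By \eqref{eq-Phi} and the spectral theorem, $\Phi_t(w)=\int F\,d\nu_t$, where $\nu_t$ is a probability measure on $[0,\infty)$ that does not depend on $F$. Apply this to the functions $e^{-\lambda}$ and $e^{-2\lambda}$. By \eqref{eq-Folner} and Lemma \ref{lem-LLN},
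\[
\int(e^{-\lambda}-e^{-w})^2\,d\nu_t(\lambda)\to0\qquad(t\to\infty).
\]
Hence $\nu_t$ concentrates at $w$, and $\Phi_t(w)\to F(w)$. By Vitali's theorem, $\Phi_t$ converges in the open sector to a holomorphic extension of $F$ bounded by $M$.
\end{proof}

\section{A characterization of polynomial growth}

\subsection{Virtually nilpotent quotients}
The following bound will make our induction stop.

\begin{proposition}\label{prop-Hirsch}
Suppose that a generating Laplacian $\Delta_\mu$ on an amenable group $G$ satisfies $(H_p)$ with order $s$. If $Q$ is a virtually nilpotent quotient of $G$ of Hirsch length $h$, then $h\,|1/p-1/2|\le s+1$.
\end{proposition}

We rely on two known theorems. The first is due to Martini, M\"uller and Nicolussi Golo \cite[Theorem 1.1]{MMN}. If a sub-Laplacian with bracket generating distribution on an $h$-dimensional manifold satisfies a Mikhlin--H\"ormander estimate on $L^p$ with a scale invariant local Sobolev norm of order $\alpha$, then $\alpha\ge h|1/p-1/2|$. By Sobolev embedding, $(H_p)$ with order $s$ gives such an estimate with $\alpha=s+1$.

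The second is Ishiwata's central limit theorem for nilpotent covering graphs \cite{Is}. Let $\bar\mu$ be a finitely supported symmetric generating probability measure on an infinite virtually nilpotent group $Q$. Let $\Lambda$ be a torsion-free nilpotent subgroup of finite index, and let $\Phi$ be a $\Lambda$-equivariant map from the Cayley graph of $Q$ to the Malcev completion of $\Lambda$. Identify this completion, as a manifold, with the associated stratified group $\mathbb G$. It has dimension $h$, dilations $\tau_\epsilon$ and some homogeneous dimension $D$. Write $f_\epsilon=f\circ\tau_\epsilon\circ\Phi$. Then there is a left invariant sub-Laplacian $\mathcal L\ge0$ on $\mathbb G$, given by an inner product on the first layer, such that for $f\in C_c(\mathbb G)$
\begin{equation}\label{eq-CLT}
\big\|\bar\mu^nf_\epsilon-(e^{-t\mathcal L}f)_\epsilon\big\|_\infty\to0\qquad\text{as }\epsilon\to0,\ n\epsilon^2\to t>0 .
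\end{equation}
Since $\Phi(Q)$ consists of finitely many translates of a cocompact lattice, Riemann sums converge. That is, for some $c>0$,
\begin{equation}\label{eq-Riemann}
\epsilon^D\sum_{x\in Q}f_\epsilon(x)\to c\int_{\mathbb G}f,\qquad f\in C_c(\mathbb G).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-Hirsch}]
We may assume that $Q$ is infinite. Let $\bar\mu$ be the image of $\mu$, and let $\bar\Delta$ be its Laplacian. For $F\in C_c^s(0,\infty)$, choose polynomials $P_j\to F$ in $C^s[0,3]$. By $(H_p)$, applied after a cutoff equal to $1$ on $[0,2]$, we have $P_j(\Delta_\mu)\to F(\Delta_\mu)$ in norm on $\ell^p(G)$. Also $P_j(\bar\Delta)\to F(\bar\Delta)$ on $\ell^2(Q)$. So Lemma \ref{lem-quotient} gives
\begin{equation}\label{eq-HQ}
\|F(\bar\Delta)\|_{p\to p}\le C\|F\|_{(s)} .
\end{equation}

For $f,g\in C_c(\mathbb G)$ we claim that
\[
\epsilon^D\big\langle F(\epsilon^{-2}\bar\Delta)f_\epsilon,g_\epsilon\big\rangle\to c\,\langle F(\mathcal L)f,g\rangle .
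\]
For $F(\lambda)=e^{-t\lambda}$, this follows from \eqref{eq-Riemann} and from \eqref{eq-CLT}, averaged over a Poisson variable $n$ of mean $t\epsilon^{-2}$. For small $\epsilon$, both sides are bounded by a constant times $\|F\|_\infty$. By the Stone--Weierstrass theorem, the claim holds for every $F\in C_0[0,\infty)$.

The norm $\|F\|_{(s)}$ is dilation invariant, and $\epsilon^D\|f_\epsilon\|_p\|g_\epsilon\|_{p'}\to c\|f\|_p\|g\|_{p'}$ by \eqref{eq-Riemann}. Hence \eqref{eq-HQ} holds with $\mathcal L$ in place of $\bar\Delta$. Since $\mathcal L$ is injective, smooth truncation near $0$ and $\infty$ removes the restriction on the support of $F$. Thus $\mathcal L$ satisfies $(H_p)$ with order $s$, and the theorem of \cite{MMN} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Assume (a). The support of any $\mu$ generates a group of polynomial growth, so (b) follows from \cite{Al}.

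Assume (b), and let $\mu$ be generating, with support $S$. By H\"older's inequality, $1=\|\mu^n\|_1\le|S|^{n/p'}\|\mu^n\|_p$. Together with \eqref{eq-real}, this gives
\[
r_2(\mu)\ge r_p(\mu)\ge|S|^{-1/p'} .
\]
Letting $p\to1$, we find that $r_2(\mu)=1$. So $G$ is amenable by Kesten's criterion, and (c) holds.

Assume (c). By \eqref{eq-real} and Proposition \ref{prop-dilation}, $G$ contains no dilation. We construct finitely generated normal subgroups $G=K_0\supset K_1\supset\cdots$ such that $G/K_n$ is virtually nilpotent of Hirsch length at least $n$. The construction continues as long as $K_n$ is infinite.

Suppose that $K_n$ is infinite. It is amenable, and a generating Laplacian $\Delta$ of $K_n$ satisfies $(H_p)$. In particular, $\sup_t\|F(t\Delta)\|_{p\to p}<\infty$ for a nonzero $F\in C_c^\infty(0,\infty)$. Such a function has no holomorphic extension, so $K_n$ has property $\HFD$ by Theorem \ref{thm-holo}. By Shalom's theorem \cite{Sh}, some subgroup $L$ of finite index in $K_n$ has infinite abelianization. This persists in subgroups of finite index, and $K_n$ is finitely generated, so we may take $L$ characteristic in $K_n$.

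Put $K_{n+1}=[L,L]$. This subgroup is normal in $G$, and $G/K_{n+1}$ is virtually polycyclic of Hirsch length at least $n+1$. By Lemma \ref{lem-MW}, $K_{n+1}$ is finitely generated and $G/K_{n+1}$ is virtually nilpotent.

Proposition \ref{prop-Hirsch}, applied to one fixed generating Laplacian of $G$, bounds $n$. So some $K_n$ is finite, and $G$ is virtually polycyclic. By Lemma \ref{lem-MW} it is virtually nilpotent, and hence of polynomial growth \cite{Wo}. \qed

\section{Spectral multipliers on the lamplighter group}

The Cayley graph in Theorem \ref{thm-lamp} has vertices $(\omega,x)$, where $x\in\ZZ$ and $\omega$ is a finitely supported configuration of lamps on the edges of $\ZZ$. A step of the walk crosses an edge adjacent to $x$ and randomizes its lamp. The spectral theory of this walk is known to reduce to that of finite intervals \cite{GZ,LNW}. We need a pointwise form of this reduction.

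For an interval $I=[i_0,i_1]\subset\ZZ$, let $\ell(I)=i_1-i_0$, and let $\Pi_I$ be the average over the lamps on the edges of $I$. For $r\ge1/2$ define
\[
A_rf(\cdot,x)=\sum_{y\in\ZZ}\ \sum_{I\ni x,y}r^{-3}\Big(1+\frac{\ell(I)}r\Big)^{-4}\Pi_If(\cdot,y).
\]
This operator is symmetric and preserves positivity.

\begin{lemma}\label{lem-max}
We have $A_r1\les1$, and $f\mapsto\sup_rA_r|f|$ is bounded on $\ell^q(G)$ for $1<q<\infty$.
\end{lemma}

\begin{proof}
For fixed $x$ and $y$, the sum of the coefficients is at most
\[
\sum_{\ell\ge|x-y|}(\ell+1)r^{-3}(1+\ell/r)^{-4}\les r^{-1}(1+|x-y|/r)^{-2}.
\]
So $A_r1\les1$, and $A_r|f|$ is controlled by the Hardy--Littlewood maximal function, in the variable $y$, of $\sup_{I\ni y}\Pi_I|f|(\cdot,y)$. For fixed $y$ we have $\Pi_I=\Pi_{[i_0,y]}\Pi_{[y,i_1]}$, and each factor runs through a monotone family of conditional expectations. Two applications of Doob's inequality give the result.
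\end{proof}

\begin{lemma}\label{lem-kernel}
Let $r\ge1/2$, and let $F$ be supported in $[r^{-2}/4,4r^{-2}]$ with $\|F(r^{-2}\cdot)\|_{C^4}\le1$. Then $|F(\Delta)f|\les A_r|f|$.
\end{lemma}

\begin{proof}
Let $\Delta_I$ be the Laplacian of the simple random walk on $\ZZ$ killed on leaving $I$. Let $K_I(x,y)$ be the kernel of $F(\Delta_I)$, extended by zero, and put
\[
\kappa_I=K_{[i_0,i_1]}-K_{[i_0+1,i_1]}-K_{[i_0,i_1-1]}+K_{[i_0+1,i_1-1]} .
\]
Suppose first that $F$ is an arbitrary polynomial. A path in $\ZZ$ with range $I$ acts on the lamps by $\Pi_I$. Sorting paths by their range and using inclusion--exclusion, we get
\begin{equation}\label{eq-range}
F(\Delta)f(\cdot,x)=\sum_y\sum_{I\ni x,y}\kappa_I(x,y)\,\Pi_If(\cdot,y).
\end{equation}

For $F\in C^4[0,2]$, let $K(n)$ be the Fourier coefficients of $F(1-\cos\vartheta)$, and let $K''(n)=K(n+1)-2K(n)+K(n-1)$. For $\alpha<\beta$ and $x,y\in[\alpha,\beta]$, the method of images gives
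\[
K_{[\alpha+1,\beta-1]}(x,y)=\sum_{k\in\ZZ}\Big[K\big(y-x+2k(\beta-\alpha)\big)-K\big(x+y-2\alpha+2k(\beta-\alpha)\big)\Big].
\]
Both sides vanish when $x$ or $y$ is an endpoint of $[\alpha,\beta]$. So, for $\ell=\ell(I)\ge1$ and $x,y\in I$, the number $\kappa_I(x,y)$ is the mixed difference of the right side over $\alpha\in\{i_0-1,i_0\}$ and $\beta\in\{i_1,i_1+1\}$.

Terms that are independent of $\alpha$ or of $\beta$ drop out. These are the first term with $k=0$, and the second with $k=0,-1$. In every other term, the four arguments have the same sign and modulus at least $|k|\ell$. Up to sign, its mixed difference is a sum of $O(k^2)$ values of $K''$ at intermediate points. Hence
\begin{equation}\label{eq-kappa}
|\kappa_I(x,y)|\les\sum_{k\ge1}k^2\sup_{|n|\ge k\ell}|K''(n)| .
\end{equation}
For $\ell=0$ we have $\kappa_I(x,x)=F(1)$. In particular $|\kappa_I|\les(1+\ell)^{-4}\|F\|_{C^4[0,2]}$, which is summable over $y$ and $I$. So \eqref{eq-range} extends to $C^4[0,2]$ by polynomial approximation.

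Now let $F$ be as in the statement. Four integrations by parts give
\[
|K''(n)|\les r^{-3}(1+|n|/r)^{-4}.
\]
The smallest eigenvalue of $\Delta_I$ is $1-\cos(\pi/(\ell+2))\ge2(\ell+2)^{-2}$. Thus $\kappa_I=0$ unless $r\le2(\ell+2)$. In that range, \eqref{eq-kappa} and the formula for $\ell=0$ give $|\kappa_I|\les r^{-3}(1+\ell/r)^{-4}$. Inserting this in \eqref{eq-range} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lamp}]
By duality we may take $p>2$. Let $\|F\|_{(4)}\le1$, and put $\varphi(\lambda)=\lambda e^{-\lambda}$ and $F_t(\lambda)=F(\lambda)\varphi(t\lambda)$. Decompose $F_t$ by a smooth partition of unity subordinate to the intervals $[4^{-j-1},4^{-j+1}]$. Lemma \ref{lem-kernel} gives
\[
|F_t(\Delta)g|\les B_t|g|,\qquad B_t=\sum_{j\ge-1}\min(4^{-j}t,4^j/t)\,A_{2^j}.
\]
The coefficients have a sum bounded uniformly in $t$. By the Cauchy--Schwarz inequality, $|F_t(\Delta)g|^2\les B_t(|g|^2)$. So for every $v\ge0$ and every family $(g_t)$,
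\[
\sum_Gv\int_0^\infty|F_t(\Delta)g_t|^2\frac{dt}t\les\sum_G\big(\sup_rA_rv\big)\int_0^\infty|g_t|^2\frac{dt}t .
\]
Taking $v$ in the unit ball of $\ell^{(p/2)'}$ and using Lemma \ref{lem-max}, we obtain
\begin{equation}\label{eq-square}
\Big\|\Big(\int_0^\infty|F_t(\Delta)g_t|^2\frac{dt}t\Big)^{1/2}\Big\|_p\les\Big\|\Big(\int_0^\infty|g_t|^2\frac{dt}t\Big)^{1/2}\Big\|_p .
\end{equation}

Since $\Delta$ is injective on $\ell^2(G)$, for finitely supported $f$ and $g$ we have
\[
\langle F(\Delta)f,g\rangle=\frac{27}2\int_0^\infty\big\langle F_t(\Delta)\varphi(t\Delta)f,\varphi(t\Delta)g\big\rangle\frac{dt}t .
\]
By Stein's Littlewood--Paley inequality for symmetric Markov semigroups \cite{St}, the square function $f\mapsto(\int_0^\infty|\varphi(t\Delta)f|^2dt/t)^{1/2}$ is bounded on $\ell^p$ and on $\ell^{p'}$. With \eqref{eq-square}, this yields $|\langle F(\Delta)f,g\rangle|\les\|f\|_p\|g\|_{p'}$.
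\end{proof}

\end{document}
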